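\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cD{\mathcal D}
\def\cP{\mathcal P}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\Dec{\operatorname{Dec}}
\def\Id{\mathrm{Id}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title[The critical decoupling constant in $\R^3$]{The sharp growth of the critical decoupling constant for positively curved surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\ell^2$ decoupling inequality of Bourgain and Demeter for a smooth surface of positive curvature in $\R^3$, at the critical exponent $4$. We show that for every such surface, in particular for the paraboloid and the sphere, the best constant at thickness $\delta$ is comparable to $(\log 1/\delta)^{1/4}$.
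\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be a real $C^\infty$ function on an open set $\Omega\subset\R^2$, with positive definite Hessian $h''$, and let $K\subset\Omega$ be compact with nonempty interior. Up to rigid motions, every compact smooth surface of positive Gaussian curvature is covered by finitely many graphs of this type. For small $\delta>0$ we put $\sigma=\delta^{1/2}$, and we attach to each $\theta\in\sigma\Z^2\cap K$ the cap
\[
\mathcal C_\theta=\{(\xi,\tau)\in\R^2\times\R:\ |\xi-\theta|\le\sigma,\ |\tau-h(\xi)|\le\delta\}.
\]
The decoupling constant $\Dec(\delta)$ is the smallest number such that
\begin{equation}\label{dec}
\Big\|\sum_\theta F_\theta\Big\|_{L^4(\R^3)}\le\Dec(\delta)\Big(\sum_\theta\|F_\theta\|_{L^4(\R^3)}^2\Big)^{1/2}
\end{equation}
for all Schwartz functions $F_\theta$ with Fourier support in $\mathcal C_\theta$. The exponent $4$ is critical: for larger exponents a power of $\delta$ is lost. Bourgain and Demeter \cite{BD} proved that $\Dec(\delta)\le C_\varepsilon\delta^{-\varepsilon}$ for all $\varepsilon>0$. The constant is known to be unbounded, and the problem is to find its true order of growth.

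\medskip

Sharp results are known for lattice exponential sums. Improving on Bourgain \cite{Bo}, Herr and Kwak \cite{HK} showed by incidence geometry that on the square torus, for $f$ with frequencies of size at most $N$,
\begin{equation}\label{hk}
\|e^{it\Delta}f\|_{L^4([0,1]\times T^2)}\le C(\log N)^{1/4}\|f\|_{L^2(T^2)},
\end{equation}
and this is optimal. The estimate was extended to some irrational tori by Liang, Shen and Wang \cite{LSW}, and to irrational dispersion coefficients by Wang and Xiong \cite{WX}. For the parabola in $\R^2$, where the critical exponent is $6$, Guth, Maldague and Wang \cite{GMW} bounded the decoupling constant by a power of the logarithm. The sharp one dimensional analogue of (\ref{hk}) was obtained recently by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and by Li and Yung \cite{LY}; see also \cite{Par}. In (\ref{hk}) each cap carries a bounded number of exponentials, whose coefficients may be taken nonnegative, so that the question becomes a weighted count of parallelograms. No such reduction is available in (\ref{dec}). To our knowledge, the order of $\Dec(\delta)$ had not been determined for any of these surfaces.

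\medskip

We determine it here for all of them. One of our estimates resembles an argument in Godet's work \cite{Go} on the Davey--Stewartson system. Godet proves Strichartz estimates that are uniform under dilation of the torus and translation of the frequency square. He uses them to bound quartic integrals $\int E(u_1u_2)u_3u_4$, where $E$ is a nonlocal operator of order zero: the factors are cut into translated frequency squares, and $E$ is only required to be bounded on $L^2$. Integrals of this kind appear when one differentiates the $L^4$ norm of a Gaussian frequency localization of $\sum F_\theta$ with respect to the width of the Gaussian. We show that their main part has a sign, and we estimate the rest by a similar device. Each dyadic scale then adds a bounded amount to $\Dec(\delta)^4$, instead of multiplying it by a constant.

\begin{rem}
Heat flow monotonicity was used in restriction theory by Bennett, Carbery and Tao \cite{BCT}, and for Euclidean Strichartz norms by Bennett, Bez, Carbery and Hundertmark \cite{BBCH}; see also \cite{BB}. The combination of telescoping, symmetry and positivity for a quartic form is close in spirit to the work of Kova\v c \cite{Ko} and Durcik \cite{Du} on entangled singular integrals. Our proof uses neither \cite{BD} nor an incidence theorem.
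\end{rem}

\section{Statement of the result and remarks}

\begin{thm}\label{main}
\noindent 1) For $h$ and $K$ as above, there exist $C,\delta_0>0$ such that for all $0<\delta<\delta_0$,
\begin{equation}\label{sharp}
C^{-1}\Big(\log\frac1\delta\Big)^{1/4}\le\Dec(\delta)\le C\Big(\log\frac1\delta\Big)^{1/4}.
\end{equation}

\smallskip

\noindent 2) Let $T^3$ be any flat three dimensional torus. There exists $C>0$ such that for all $\lambda\ge2$ and all $f$ on $T^3$ whose frequencies $k$ satisfy $\big||k|-\lambda\big|\le1/\lambda$,
\begin{equation}\label{eigen}
\|f\|_{L^4(T^3)}\le C(\log\lambda)^{1/4}\|f\|_{L^2(T^3)}.
\end{equation}
\end{thm}

The second point is a consequence of the first. It applies in particular to eigenfunctions of the Laplacian, for which \cite{BD} gives the loss $\lambda^\varepsilon$. We do not claim that (\ref{eigen}) is optimal. It comes from a bound for arbitrary $\delta^{1/2}$-separated frequencies near the surface, see (\ref{discrete}) below, which for $h(\xi)=|\xi|^2$ gives back (\ref{hk}) on every flat two dimensional torus.

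\medskip

The usual passage from the paraboloid to other surfaces \cite{PS}, \cite{BD} applies the inequality about $\log\log(1/\delta)$ times, and would not preserve (\ref{sharp}). We therefore treat all surfaces directly, in isothermal coordinates for $h''$. The sign of the curvature is essential. For the hyperbolic operator considered in \cite{Go}, the loss in (\ref{hk}) is $N^{1/4}$ \cite{Wa}.

\section{Proof of the result}

\textbf{Strategy of the proof.} We localize $F=\sum F_\theta$ in frequency by a Gaussian with center $z$ and width $R$, and we integrate in $z$ the square of the $L^4$ norm. For $R=\sigma$ this is controlled by the decoupled norm, and for $R\to\infty$ it controls $\|F\|_{L^4}^2$. In Step 1 we prove a lower bound for a quartic form. In Step 2 we deduce that a small modification of the integrand is a subsolution of the heat equation in $(z,R^2)$, up to an error that we can integrate. This gives a recursive inequality, solved in Step 3. Step 4 contains the lower bound in (\ref{sharp}) and Step 5 the proof of (\ref{eigen}).

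\medskip

\textbf{Notations.} Fix $\xi_0\in K$. We use the existence of isothermal coordinates (see \cite{Ch}): near any point, a smooth Riemannian metric on a surface is a positive smooth multiple of the pullback of the Euclidean metric by a smooth diffeomorphism. So there are a closed disc $\cD\subset\Omega$ with center $\xi_0$ and radius $r_0\le1$, and smooth maps $Z:\cD\to\R^2$ and $\mu:\cD\to(0,\infty)$, such that
\begin{equation}\label{iso}
Z'(\xi)^TZ'(\xi)=\mu(\xi)h''(\xi).
\end{equation}
For the paraboloid one may take $Z(\xi)=\xi$. We shrink $\cD$ so that $\|Z'(\xi)Z'(\xi_0)^{-1}-\Id\|\le1/2$ on $\cD$. Then all averages of $Z'$ are invertible and $Z$ is bi-Lipschitz. A number $\rho_0\le r_0/20$ will be chosen in Step 3, and we assume $\sigma\le\rho_0$. In Steps 1 and 2, the constants implied by $\lesssim$ depend only on $h$, $Z$, $\cD$ and fixed smooth functions. In particular they do not depend on $\rho_0$ or $\delta$. We write $\|\cdot\|_4$ for the norm of $L^4(\R^2_x\times\R_t)$ and $m(D)$ for a Fourier multiplier in $x$.

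A \emph{scale} is a number $B=2^j\sigma$ with $j\ge0$ an integer, and $\cP_B$ is the set of squares $B(k+[0,1)^2)$, $k\in\Z^2$. The center of $Q\in\cP_B$ is $\xi_Q$. An \emph{admissible sum} is a sum $G=\sum G_\theta$ over $\theta\in\sigma\Z^2$, $|\theta-\xi_0|\le\rho_0$, where $G_\theta$ is Schwartz with Fourier support in $\mathcal C_\theta$. Multipliers act on such sums term by term. We set
\[
G_Q=\sum_{\theta\in Q}G_\theta,\qquad \tn{G}_B^2=\sum_{Q\in\cP_B}\|G_Q\|_4^2 .
\]
Let $d(B)$ be the best constant such that, for all admissible sums,
\begin{equation}\label{dB}
\tn{G}_B^2\le d(B)\,\tn{G}_\sigma^2 .
\end{equation}
It is enough to test (\ref{dB}) on sums whose indices lie in a single square of $\cP_B$. Hence $d$ is nondecreasing, and $1\le d(B)\le(B/\sigma)^2$ by the Cauchy--Schwarz inequality.

Write $G(x,t)=\int\widehat G(\xi,t)e^{ix\cdot\xi}d\xi$. For a bounded symbol $m$ on the set of parallelograms $\xi_1+\xi_3=\xi_2+\xi_4$ in $\cD^4$, let
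\[
\Lambda(m;G_1,\dots,G_4)=(2\pi)^2\int m\;\widehat G_1(\xi_1,t)\overline{\widehat G_2(\xi_2,t)}\widehat G_3(\xi_3,t)\overline{\widehat G_4(\xi_4,t)}\,d\xi_1d\xi_2d\xi_3dt .
\]
We write $\Lambda(m;G)$ when the four functions are equal to $G$, so that $\Lambda(1;G)=\|G\|_4^4$. The sides of the parallelogram are
\[
a=\xi_1-\xi_2=\xi_4-\xi_3,\qquad b=\xi_1-\xi_4=\xi_2-\xi_3,
\]
and $\hat a=a/|a|$, $\hat b=b/|b|$. Exchanging the indices $2$ and $4$ exchanges $a$ and $b$. Finally, fix a smooth $\varphi:\R^2\to[0,1]$ equal to $1$ on the unit disc and supported in the disc of radius $2$. We set
\[
\varphi_B=\varphi(\cdot/B),\qquad p_B=1-\varphi_B,\qquad\psi_B=p_B-p_{2B}.
\]

\medskip

\textbf{Step 1.} In this step and the next, we fix a scale $\rho=2^J\sigma\le\rho_0$, a square $Q_0\in\cP_\rho$, and a nonzero admissible sum $F$ whose indices lie in $Q_0$. For $z\in\R^2$ and $R\ge\sigma$, let
\[
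g(\zeta)=e^{-|\zeta-z|^2/(2R^2)},\qquad w(\xi)=g(Z(\xi))^{1/2},
\]
and let $B_R$ be the largest scale not exceeding $\min(R,\rho)$. With
\[
\zeta_j=Z(\xi_j),\qquad c=\frac14\sum_{j=1}^4\zeta_j,\qquad r^2=\frac14\sum_{j=1}^4|\zeta_j-c|^2,
\]
we have
\begin{equation}\label{prod}
w(\xi_1)w(\xi_2)w(\xi_3)w(\xi_4)=e^{-(|c-z|^2+r^2)/R^2}.
\end{equation}

Let $C_0$ be three times the Lipschitz constant of $Z$. For a scale $B\le\rho$ and $Q\in\cP_B$ contained in $Q_0$, let $\zeta_Q=Z(\xi_Q)$, and let $\pi_Q$ be the uniform probability measure on the disc with center $\zeta_Q$ and radius $(C_0+3)B$. For $v\in\R^2$ we define
\[
\nu_B=\sum_{Q\in\cP_B,\ Q\subset Q_0}\|F_Q\|_4^2\,\pi_Q,\qquad E_B(v)=\Big(\int g\,d\nu_B\Big)\Big(\int|\zeta-v|^2g\,d\nu_B\Big).
\]
The total mass of $\nu_B$ is $\tn{F}_B^2$. We also put
\[
S=S_J=\sum_{j=0}^J4^{-j}d(2^j\sigma)^2\ge1 .
\]
The goal of this step is the following estimate.

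\begin{pro}[\textbf{Almost positivity}]\label{pos}
There exists $C_1>0$, depending only on $h$, $Z$ and $\cD$, such that for all $z,v\in\R^2$ and $R\ge\sigma$,
\[
\Lambda\big(|c-v|^2-r^2;\,w(D)F\big)\ge-C_1\big(S\,E_\sigma(v)+B_R\,E_{B_R}(v)\big).
\]
\end{pro}

\textbf{Exact rectangles.} Here is where the sign comes from. On the paraboloid, the parallelograms that contribute satisfy $a\cdot b=O(\delta)$. If $a\cdot b=0$, then $|c-v|^2-r^2=(\xi_1-v)\cdot(\xi_3-v)$ can be computed in the orthonormal basis $(\hat a,\hat b)$. It is a sum of two terms, each the product of the signed distances from $v$ to two opposite sides. Such a product turns $\Lambda$ into the integral of a square.

\medskip

\textbf{General case.} We need two lemmas for the errors. The first resembles the treatment of the nonlocal term in \cite{Go}.

\begin{lem}[\textbf{Nonlocal quartic estimates}]\label{nonlocal}
Let $\Theta(\xi_1,\dots,\xi_4,\hat a,\hat b)$ be a fixed smooth function on $\cD^4\times\mathbb S^1\times\mathbb S^1$, let $|\kappa|\le1$ be measurable, and let $G_1,\dots,G_4$ be admissible sums. For every scale $B$,
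\begin{equation}\label{n1}
\big|\Lambda\big(\Theta\,\kappa(a)\,B|b|^{-1}\psi_B(b);G_1,\dots,G_4\big)\big|\lesssim\prod_j\tn{G_j}_B .
\end{equation}
If $\Theta$ does not depend on $\hat b$, then also
\begin{align}
|\Lambda(\Theta\,\kappa(a)\varphi_\sigma(b);G_1,\dots,G_4)|&\lesssim\prod_j\tn{G_j}_\sigma,\label{n2}\\
|\Lambda(\Theta\,\kappa(a);G_1,\dots,G_4)|&\lesssim\prod_j\|G_j\|_4 .\label{n3}
\end{align}
The same holds with the roles of $a$ and $b$ exchanged.
\end{lem}

\begin{proof}
All frequencies lie within $r_0/2$ of $\xi_0$. After a smooth cutoff, we may expand $\Theta$ in a Fourier series in $\xi_1,\dots,\xi_4$, $\arg a$, $\arg b$, with rapidly decreasing coefficients. A factor $e^{ik\cdot\xi_j}$ translates $G_j$ and changes none of its norms. A factor $e^{il\arg a}$ can be included in $\kappa$. By Plancherel's theorem and H\"older's inequality,
\begin{equation}\label{basic}
|\Lambda(\kappa(a);G_1,\dots,G_4)|=\Big|\int\kappa(D)(G_1\overline{G_2})\,G_3\overline{G_4}\,dxdt\Big|\le\prod_j\|G_j\|_4,
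\end{equation}
which proves (\ref{n3}).

For (\ref{n1}) and (\ref{n2}) it remains to consider symbols $\kappa(a)\chi(b)$, where either $\chi(b)=B|b|^{-1}\psi_B(b)e^{il\arg b}$, or $\chi=\varphi_B$ with $B=\sigma$ and $l=0$. By scaling, $\chi(b)=\int\tilde\chi(x')e^{ix'\cdot(\xi_1-\xi_4)}dx'$ with $\|\tilde\chi\|_{L^1}\lesssim(1+|l|)^2$. So (\ref{basic}) holds for $\kappa(a)\chi(b)$, with this extra factor. We apply it to the pieces $(G_j)_{Q_j}$, $Q_j\in\cP_B$. Since $|b|\le4B$ on the support of $\chi$, a term vanishes unless $Q_1$ is at distance $O(B)$ from $Q_4$ and $Q_2$ is at distance $O(B)$ from $Q_3$. The Cauchy--Schwarz inequality in the pairs $(Q_1,Q_4)$ and in the pairs $(Q_2,Q_3)$ gives the bound $C(1+|l|)^2\prod_j\tn{G_j}_B$, and we sum the Fourier series. For the last assertion, exchange $G_2$ and $G_4$.
\end{proof}

Put $z_*=z$ if $R<\rho$, and $z_*=\zeta_{Q_0}$ if $R\ge\rho$.

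\begin{lem}[\textbf{Gaussian localization}]\label{gauss}
Let $y$ be a component of $Z-v$, let $\ell$ be a component of $(Z-z_*)/B_R$, and let $\alpha,\beta\in\{0,1\}$. Then, uniformly in $z$, $v$ and $R\ge\sigma$,
\begin{align}
\tn{(y^\alpha w)(D)F}_\sigma^2&\lesssim\int|\zeta-v|^{2\alpha}g\,d\nu_\sigma,\label{g1}\\
\|(\ell^\beta y^\alpha w)(D)F\|_4^2&\lesssim\int|\zeta-v|^{2\alpha}g\,d\nu_{B_R}.\label{g2}
\end{align}
\end{lem}

\begin{proof}
Let $B\in\{\sigma,B_R\}$, so that $B\le\min(R,1)$, and let $Q\in\cP_B$, $Q\subset Q_0$. The frequencies of $F_Q$ lie within $2B$ of $\xi_Q$. Cutting off a multiplier $m$ and estimating the $L^1$ norm of its kernel, we get
\begin{equation}\label{mult}
\|m(D)F_Q\|_4\lesssim\max_{|\gamma|\le2}\ \sup_{|\xi-\xi_Q|\le3B}B^{|\gamma|}|\partial^\gamma m(\xi)|\ \|F_Q\|_4 .
\end{equation}
Set $s_Q=B|\zeta_Q-z|/R^2$. We use the formula
\begin{equation}\label{shift}
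g(\zeta_Q+\eta)=g(\zeta_Q)\exp\Big(\frac{\eta\cdot(z-\zeta_Q)}{R^2}-\frac{|\eta|^2}{2R^2}\Big).
\end{equation}
On the disc $|\xi-\xi_Q|\le3B$ it gives $w^2\le g(\zeta_Q)e^{C_0s_Q}$. On the same disc, $B^{|\gamma|}|\partial^\gamma\log w|\lesssim1+s_Q$ for $|\gamma|=1,2$. Hence
\[
\|(y^\alpha w)(D)F_Q\|_4^2\lesssim(1+s_Q)^4e^{C_0s_Q}g(\zeta_Q)\,(B+|\zeta_Q-v|)^{2\alpha}\,\|F_Q\|_4^2 .
\]
Consider now the disc of radius $B$ whose center is at distance $(C_0+2)B$ from $\zeta_Q$ in the direction of $z$ (in any direction if $z=\zeta_Q$). It lies in the support of $\pi_Q$. By (\ref{shift}) we have $g\gtrsim g(\zeta_Q)e^{(C_0+1)s_Q}$ on it, and the mean of $|\zeta-v|^2$ over it is $\gtrsim(B+|\zeta_Q-v|)^2$. Therefore
\begin{equation}\label{piece}
\|(y^\alpha w)(D)F_Q\|_4^2\lesssim e^{-s_Q/2}\,\|F_Q\|_4^2\int|\zeta-v|^{2\alpha}g\,d\pi_Q .
\end{equation}
Summing over $Q$ with $B=\sigma$ gives (\ref{g1}).

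Take now $B=B_R$. If $R\ge\rho$, the only square is $Q_0$ and the factor $\ell$ costs a constant in (\ref{mult}), so (\ref{g2}) follows. If $R<\rho$, then $B>R/2$ and $s_Q\ge|\zeta_Q-z|/(4B)$. The factor $\ell$ then costs $O(1+s_Q)$ in (\ref{mult}). The points $\zeta_Q$ are at mutual distances $\gtrsim B$, so $\sum_Q(1+s_Q)^2e^{-s_Q/2}\lesssim1$. We obtain (\ref{g2}) from (\ref{piece}) by the triangle and Cauchy--Schwarz inequalities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pos}]
We abbreviate $\Lambda(m)=\Lambda(m;G)$ with $G=w(D)F$. Let $y_j=\zeta_j-v$ and $e=y_1-y_2+y_3-y_4$. By the parallelogram law,
\[
|c-v|^2-r^2=\frac18\Big|\sum_jy_j\Big|^2-\frac14\sum_j|y_j|^2=\frac12(y_1\cdot y_3+y_2\cdot y_4)-\frac18|e|^2 .
\]
The exchange $1\leftrightarrow2$, $3\leftrightarrow4$ shows that $\Lambda(y_2\cdot y_4)=\overline{\Lambda(y_1\cdot y_3)}$ and that $\Lambda(|e|^2)$ is real. Thus
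\begin{equation}\label{defect}
\Lambda(|c-v|^2-r^2)=\operatorname{Re}\Lambda(y_1\cdot y_3)-\tfrac18\Lambda(|e|^2).
\end{equation}

We first extract the positive part. Let $\perp$ be the rotation by a right angle. For $\xi\ne\xi'$, set
\[
n(\xi,\xi')=\frac{(Z(\xi)-Z(\xi'))^\perp}{|Z(\xi)-Z(\xi')|},\qquad A(\xi,\xi')=n(\xi,\xi')\cdot(Z(\xi)-v)=n(\xi,\xi')\cdot(Z(\xi')-v).
\]
Write $n_{jk}=n(\xi_j,\xi_k)$, $p=p_\sigma(a)$ and $q=p_\sigma(b)$. Since $(n_{12}\cdot y_1)(n_{43}\cdot y_3)=A(\xi_1,\xi_2)A(\xi_4,\xi_3)$, we have
\begin{multline*}
\Lambda\big(p\,(n_{12}\cdot y_1)(n_{43}\cdot y_3)\big)\\
=(2\pi)^2\iint p_\sigma(a)\Big|\int A(\xi+a,\xi)\widehat G(\xi+a,t)\overline{\widehat G(\xi,t)}\,d\xi\Big|^2da\,dt\ge0 .
\end{multline*}
Exchanging $2$ and $4$, we also get $\Lambda\big(q\,(n_{14}\cdot y_1)(n_{23}\cdot y_3)\big)\ge0$. Hence
\begin{equation}\label{X}
\operatorname{Re}\Lambda(y_1\cdot y_3)\ge-|\Lambda(y_1^TXy_3)|,\qquad X=\Id-p\,n_{12}n_{43}^T-q\,n_{14}n_{23}^T .
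\end{equation}

To split $X$, we introduce the following smooth invertible matrices on $\cD^4$:
\begin{align*}
L_{jk}&=\int_0^1Z'(s\xi_j+(1-s)\xi_k)\,ds,\\
H&=\int_0^1\!\!\int_0^1h''\big(ss'\xi_1+(1-s)s'\xi_2+(1-s)(1-s')\xi_3+s(1-s')\xi_4\big)\,ds\,ds',\\
L&=Z'(\xi_1)\,h''(\xi_1)^{-1/2}H^{1/2}.
\end{align*}
We have $\zeta_j-\zeta_k=L_{jk}(\xi_j-\xi_k)$, and $L^TL=\mu(\xi_1)H$ by (\ref{iso}). On the diagonal $\xi_1=\dots=\xi_4$, the matrices $L$ and $L_{jk}$ are all equal to $Z'(\xi_1)$. On a parallelogram, the argument of $h''$ in $H$ is $\xi_3+sa+s'b$, so that
\begin{equation}\label{omega}
\omega:=h(\xi_1)-h(\xi_2)+h(\xi_3)-h(\xi_4)=a^THb=\frac{La\cdot Lb}{\mu(\xi_1)} .
\end{equation}
Let $n_a=(L\hat a)^\perp/|L\hat a|$ and $n_b=(L\hat b)^\perp/|L\hat b|$. Then $X=X_1+X_2+X_3$ with
\begin{align*}
X_1&=(1-q)(\Id-p\,n_an_a^T)+(1-p)\,q\,(\Id-n_bn_b^T),\\
X_2&=pq\,(\Id-n_an_a^T-n_bn_b^T),\\
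X_3&=p\,(n_an_a^T-n_{12}n_{43}^T)+q\,(n_bn_b^T-n_{14}n_{23}^T).
\end{align*}
In what follows we expand the matrix products, and we let each component of $y_j$ act as a multiplier on the $j$-th function.

\medskip

\textbf{Case of a short side.} The first term of $X_1$ contains the factor $1-q=\varphi_\sigma(b)$ and does not involve $\hat b$. The second has the same form with $a$ and $b$ exchanged. By (\ref{n2}) and (\ref{g1}),
\begin{equation}\label{e1}
|\Lambda(y_1^TX_1y_3)|\lesssim E_\sigma(v).
\end{equation}

\medskip

\textbf{Case of two long sides.} Two unit vectors $n,n'$ in the plane satisfy
\[
\Id-nn^T-n'n'^T=(n\cdot n')\big((n\cdot n')\Id-nn'^T-n'n^T\big).
\]
Indeed, both sides agree on $n$ and on $n'$, and the parallel case follows by continuity. By (\ref{omega}), $n_a\cdot n_b=\mu(\xi_1)\omega/(|La||Lb|)$. So the entries of $X_2$ have the form
\[
\Theta(\xi_1,\dots,\xi_4,\hat a,\hat b)\ \omega\ \frac{p_\sigma(a)p_\sigma(b)}{|a||b|}
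\]
with $\Theta$ smooth and independent of all parameters.

Let $\cL$ be the space-time multiplier $(\tau-h(\xi))/\delta$. In the affine coordinates
\[
\xi'=\frac{\xi-\theta}{\sigma},\qquad\tau'=\frac{\tau-h(\theta)-\nabla h(\theta)\cdot(\xi-\theta)}{\delta},
\]
the cap $\mathcal C_\theta$ lies in a fixed bounded set, and on a fixed neighborhood of this set the symbol of $\cL$ and its derivatives are uniformly bounded. Therefore $\tn{\cL G'}_\sigma\lesssim\tn{G'}_\sigma$ for every admissible sum $G'$. The integration in $t$ in $\Lambda$ imposes $\tau_1-\tau_2+\tau_3-\tau_4=0$, and then $\omega=\sum_j(-1)^j(\tau_j-h(\xi_j))$. We may thus replace the factor $\omega$ by four terms, in each of which $\pm\delta\cL$ acts on one of the functions.

Next, by telescoping over the scales,
\[
p_\sigma(a)p_\sigma(b)=\sum_B\big(p_B(a)\psi_B(b)+\psi_B(a)p_{2B}(b)\big).
\]
Only $B\le2\rho$ contributes, since $|a|,|b|<4\rho$ for the frequencies of $F$. We apply (\ref{n1}) with $\kappa(a)=Bp_B(a)/|a|$ to the first term, and its symmetric version to the second. Each gives a factor $B^{-2}$. The four functions have their indices in $Q_0$, so their norms $\tn{\cdot}_B^2$ are at most $d(\min(B,\rho))\tn{\cdot}_\sigma^2$. With (\ref{g1}) we obtain
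\begin{equation}\label{e2}
|\Lambda(y_1^TX_2y_3)|\lesssim\sum_{B\le2\rho}\frac{\delta}{B^2}\,d(\min(B,\rho))^2E_\sigma(v)\lesssim S\,E_\sigma(v).
\end{equation}

\medskip

\textbf{Remaining terms.} These vanish for the paraboloid. Since $n_{12}=(L_{12}\hat a)^\perp/|L_{12}\hat a|$, and similarly for $n_{43}$, the matrix $n_an_a^T-n_{12}n_{43}^T$ is a smooth function of $(\xi_1,\dots,\xi_4,\hat a)$ which vanishes on the diagonal. The other term of $X_3$ has the same property with $\hat b$ in place of $\hat a$. Moreover $e=(L_{12}-L_{43})a$, so that
\[
|e|^2=\big((L_{12}-L_{43})L_{12}^{-1}(y_1-y_2)\big)\cdot\big((L_{12}-L_{43})L_{43}^{-1}(y_4-y_3)\big),
\]
and $L_{12}-L_{43}$ vanishes on the diagonal too. By Taylor's formula, a smooth function vanishing on the diagonal is a combination, with smooth coefficients, of the components of
\[
\xi_k-\xi_1=L_{k1}^{-1}\big((\zeta_k-z_*)-(\zeta_1-z_*)\big),\qquad k=2,3,4 .
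\]
Hence $y_1^TX_3y_3$ and $|e|^2$ are finite sums of terms of the following form: a symbol as in (\ref{n3}) or its symmetric version, times one component of some $\zeta_k-z_*$, times components of $y_i$ and $y_j$ with $i\ne j$. By (\ref{n3}) and (\ref{g2}),
\begin{equation}\label{e3}
|\Lambda(y_1^TX_3y_3)|+|\Lambda(|e|^2)|\lesssim B_R\,E_{B_R}(v).
\end{equation}
The proposition follows from (\ref{defect}), (\ref{X}), (\ref{e1}), (\ref{e2}) and (\ref{e3}).
\end{proof}

\medskip

\textbf{Step 2.} We now let $z$ and $R$ vary, and we prove that
\begin{equation}\label{rec}
d(\rho)\le C_2\Big(\big((J+1)S_J\big)^{1/2}+\rho^{1/2}d(\rho)\Big),
\end{equation}
where $C_2$ depends only on $h$, $Z$ and $\cD$. For $v\in\R^2$, consider the operator
\[
\cH_v=R\partial_R-R^2\Delta_z+2(v-z)\cdot\nabla_z-\frac{2|v-z|^2}{R^2}.
\]
If $W(z,R)$ is smooth and positive, then $\cH_vW$ is a quadratic polynomial in $v$ with leading part $-2W|v|^2/R^2$. It is maximal at $v=z+R^2\nabla W/(2W)$, and
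\begin{equation}\label{max}
\max_v\cH_vW=(R\partial_R-R^2\Delta)W+\frac{R^2|\nabla W|^2}{2W}=2\sqrt W\,(R\partial_R-R^2\Delta)\sqrt W .
\end{equation}

Define
\[
U(z,R)=R^{-4}\|w(D)F\|_4^4,\qquad M_B(z,R)=R^{-2}\int g\,d\nu_B .
\]
Let $v_B$ and $V_B$ be the mean and the variance of the probability measure proportional to $g\,d\nu_B$, so that
\[
E_B(v)=R^4M_B^2\big(|v-v_B|^2+V_B\big).
\]
The function $M_B$ is positive and solves $R\partial_RM_B=R^2\Delta M_B$, and $v_B=z+R^2\nabla M_B/M_B$. By (\ref{max}), the polynomial $\cH_v(M_B^2)$ has maximum $0$, attained at $v_B$. Thus
\begin{equation}\label{HM}
\cH_v(M_B^2)=-\frac2{R^2}M_B^2\,|v-v_B|^2 .
\end{equation}
For $\Gamma=R^{-4}e^{-(|c-z|^2+r^2)/R^2}$, we compute
\[
(R\partial_R-R^2\Delta)\Gamma=\frac2{R^2}(r^2-|c-z|^2)\Gamma,\qquad\nabla\Gamma=\frac2{R^2}(c-z)\Gamma,
\]
so that $\cH_v\Gamma=-2R^{-2}(|c-v|^2-r^2)\Gamma$. By (\ref{prod}) we have $U=\Lambda(\Gamma;F)$, and Proposition~\ref{pos} gives
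\begin{equation}\label{HU}
\cH_vU\le\frac{2C_1}{R^2}\Big(SM_\sigma^2\big(|v-v_\sigma|^2+V_\sigma\big)+B_RM_{B_R}^2\big(|v-v_{B_R}|^2+V_{B_R}\big)\Big).
\end{equation}

We absorb the terms that depend on $v$ by means of (\ref{HM}). Set
\[
\Phi=\Big(U+C_1(J+1)S\,M_\sigma^2+C_1\sum_{B\le\rho}B\,M_B^2\Big)^{1/2},
\]
where the sum runs over scales. By (\ref{HM}) and (\ref{HU}), for every $v$,
\[
\cH_v(\Phi^2)\le\frac{2C_1}{R^2}\big(SM_\sigma^2V_\sigma+B_RM_{B_R}^2V_{B_R}\big).
\]
We apply (\ref{max}) with $W=\Phi^2$ and divide by $\Phi$. Since $\Phi\gtrsim((J+1)S)^{1/2}M_\sigma$ and $\Phi\gtrsim B_R^{1/2}M_{B_R}$, we find
\begin{equation}\label{sub}
(R\partial_R-R^2\Delta)\Phi\le\frac C{R^2}\Big(\Big(\frac S{J+1}\Big)^{1/2}M_\sigma V_\sigma+B_R^{1/2}M_{B_R}V_{B_R}\Big).
\end{equation}

Normalize $\tn{F}_\sigma=1$. Then $\int M_B\,dz=2\pi\tn{F}_B^2\le2\pi d(B)$, and $d(\sigma)=1$. We have $M_BV_B\le R^{-2}\int|\zeta-z|^2g\,d\nu_B$. We also have $V_B\lesssim\rho^2$, because the support of $\nu_B$ has diameter $O(\rho)$. Hence
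\[
\frac1{R^2}\int M_BV_B\,dz\lesssim\min(1,\rho^2/R^2)\,d(B).
\]
Let $I(R)=\int\Phi(z,R)\,dz$. The function $\Phi$ has Gaussian decay in $z$, locally uniformly in $R$. We integrate (\ref{sub}) against $\varphi(\varepsilon z)\,dz\,dR/R$, move the Laplacian onto the cutoff, and let $\varepsilon\to0$. For all $R_1\ge\sigma$ this gives
\begin{align}
I(R_1)-I(\sigma)&\le C\int_\sigma^\infty\Big(\Big(\frac S{J+1}\Big)^{1/2}+\min(R,\rho)^{1/2}d(\rho)\Big)\min\Big(1,\frac{\rho^2}{R^2}\Big)\frac{dR}R\nonumber\\
&\lesssim((J+1)S)^{1/2}+\rho^{1/2}d(\rho).\label{I}
\end{align}

It remains to look at the two ends. For $R=\sigma$, estimate (\ref{g2}) with $\alpha=\beta=0$ says that $\sqrt U\lesssim M_\sigma$. Therefore
\[
I(\sigma)\lesssim((J+1)S)^{1/2}+\sum_{B\le\rho}B^{1/2}d(B)\lesssim((J+1)S)^{1/2}+\rho^{1/2}d(\rho).
\]
For fixed $z'$, dominated convergence in $\Lambda$ gives $R^4U(Rz',R)\to e^{-|z'|^2}\|F\|_4^4$ as $R\to\infty$. By Fatou's lemma,
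\[
\liminf_{R\to\infty}I(R)\ge\liminf_{R\to\infty}\int R^2\sqrt{U(Rz',R)}\,dz'\ge2\pi\|F\|_4^2 .
\]
Together with (\ref{I}), this bounds $\|F\|_4^2$ by the right-hand side of (\ref{rec}). Taking the supremum over $F$ and $Q_0$ proves (\ref{rec}).

\medskip

\textbf{Step 3.} We choose $\rho_0\le r_0/20$ such that $C_2\rho_0^{1/2}\le1/2$. Since $d(\rho)$ is finite, (\ref{rec}) yields
\begin{equation}\label{rec2}
d(2^J\sigma)^2\le4C_2^2(J+1)S_J\qquad\text{whenever }2^J\sigma\le\rho_0 .
\end{equation}
Let $\varepsilon_J=4C_2^2(J+1)4^{-J}$. By the definition of $S_J$, (\ref{rec2}) implies $S_J\le S_{J-1}+\varepsilon_JS_J$ for $J\ge1$. Choose $J_0$, depending only on $C_2$, such that $\varepsilon_J\le1/2$ for $J>J_0$. The trivial bound on $d$ gives $S_{J_0}\le4^{J_0+1}$, so for all $J$ as in (\ref{rec2}),
\[
S_J\le4^{J_0+1}\prod_{j>J_0}(1+2\varepsilon_j)\le C .
\]
Returning to (\ref{rec2}), we get $d(2^J\sigma)\le C(J+1)^{1/2}$, with $C$ independent of $\delta$.

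We take the largest $J$ with $2^J\sigma\le\rho_0$, so that $J+1\lesssim\log(1/\delta)$. The disc $|\xi-\xi_0|\le\rho_0$ meets at most $25$ squares of $\cP_{2^J\sigma}$. Hence (\ref{dec}) holds with constant $C(\log1/\delta)^{1/4}$ when all indices lie in this disc. The compact set $K$ is covered by finitely many such discs, chosen independently of $\delta$. The triangle inequality gives the upper bound in (\ref{sharp}).

\medskip

\textbf{Step 4.} For the lower bound, we transplant to a small piece of the surface the classical example showing that (\ref{hk}) is sharp (see \cite{HK} and the references there). Let $\xi_0$ be an interior point of $K$ and $T=C_3(h''(\xi_0)/2)^{-1/2}$, with $C_3$ so large that $|Tk|\ge4|k|$ for all $k$. For $k\in\Z^2$ with $|k|\le N=c_0\sigma^{-1/3}$, set
\[
\xi^k=\xi_0+\sigma Tk,\qquad\tau^k=h(\xi_0)+\nabla h(\xi_0)\cdot(\xi^k-\xi_0)+C_3^2\delta|k|^2 .
\]
By Taylor's formula, $|\tau^k-h(\xi^k)|\le C(\sigma N)^3\le\delta/2$ if $c_0$ is small. Each $\xi^k$ is within $\sigma/\sqrt2$ of a point of $\sigma\Z^2$. These points are distinct, and they lie in $K$ for small $\delta$.

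Let $\eta$ be a Schwartz function on $\R^3$ with Fourier support in the unit ball and with $|\eta|\ge1$ on the unit ball. For small $\varepsilon$, the functions $F^k=\eta(\varepsilon x,\varepsilon t)e^{i(\xi^k\cdot x+\tau^kt)}$ have Fourier supports in distinct caps. Since $|\eta|^4$ has compact Fourier support, we also have, for small $\varepsilon$,
\[
\Big\|\sum_kF^k\Big\|_4^4=\varepsilon^{-3}\|\eta\|_4^4\,\mathcal N,\qquad\Big(\sum_k\|F^k\|_4^2\Big)^2\lesssim\varepsilon^{-3}\|\eta\|_4^4\,N^4 .
\]
Here $\mathcal N$ counts the quadruples with $|k_j|\le N$, $k_1+k_3=k_2+k_4$ and $|k_1|^2+|k_3|^2=|k_2|^2+|k_4|^2$. Among them are the rectangles
\[
(k,\ k+ju,\ k+ju+j'u^\perp,\ k+j'u^\perp),
\]
where $|k|\le N/3$, $u\in\Z^2$ is primitive, and $1\le j,j'\le N/(3|u|)$. Primitive vectors have positive density, so
\[
\mathcal N\gtrsim N^2\sum_{\substack{u\text{ primitive}\\|u|\le N/3}}\frac{N^2}{|u|^2}\gtrsim N^4\log N .
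\]
Thus $\Dec(\delta)^4\gtrsim\log N\gtrsim\log(1/\delta)$, and the first point of Theorem~\ref{main} is proved.

\medskip

\textbf{Step 5.} Fix $C_4\ge1$. Let $\Xi$ be a set of points $\Upsilon=(\xi,\tau)$ with $\xi\in K$ and $|\tau-h(\xi)|\le C_4\delta$, at mutual distances at least $\delta^{1/2}/C_4$. We claim that for small $\delta$, all $Y_0\in\R^3$ and all coefficients $c_\Upsilon$,
\begin{equation}\label{discrete}
\delta^3\int_{|Y-Y_0|\le1/\delta}\Big|\sum_{\Upsilon\in\Xi}c_\Upsilon e^{i\Upsilon\cdot Y}\Big|^4dY\le C\log\frac1\delta\ \Big(\sum_{\Upsilon\in\Xi}|c_\Upsilon|^2\Big)^2 .
\end{equation}
To see this, multiply the sum by $\eta(\delta(Y-Y_0))$. We use (\ref{sharp}) for a slightly larger compact set and for the thickness $\delta'=C'\delta$, with $C'$ large. Assign each point of $\Xi$ to a nearest $\theta\in(\delta')^{1/2}\Z^2$. Each $\theta$ receives $O(1)$ points, the corresponding function $F_\theta$ has Fourier support in the cap of thickness $\delta'$, and $\|F_\theta\|_4^2\lesssim\delta^{-3/2}\sum|c_\Upsilon|^2$, the sum being over these points. This proves (\ref{discrete}).

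Let now $f$ be as in the second point of the theorem. For bounded $\lambda$, the estimate (\ref{eigen}) is trivial. For large $\lambda$, split $f$ into six parts according to the position and the sign of the largest coordinate of $k$ in absolute value. After a rotation, the points $k/\lambda$ of each part form a set $\Xi$ as above, with
\[
h(\xi)=-\sqrt{1-|\xi|^2},\qquad K=\{|\xi|\le9/10\},\qquad\delta=\lambda^{-2},
\]
and with $C_4$ depending only on the torus. Averaging (\ref{discrete}) over $Y_0$ in a period cell of $f(\cdot/\lambda)$ gives (\ref{eigen}). This ends the proof of Theorem~\ref{main}. \qed

\end{document}
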